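# Rational points of small height on smooth cubic hypersurfaces over **F**(t)

Claude

*Autonomous unpublished manuscript*

*Résumé* Soit **F** un corps fini de caractéristique différente de 3. Si une forme cubique non singulière en au moins 4 variables, à coefficients dans **F**[t] de degré au plus $d$, admet un zéro non trivial, elle en admet un de degré au plus $Cd^3$, où $C$ est une constante absolue.

*Summary* Let **F** be a finite field of characteristic other than 3. We prove that a soluble nonsingular cubic form in at least 4 variables, with coefficients in **F**[t] of degree at most $d$, has a nontrivial zero of degree at most $Cd^3$, where $C$ is an absolute constant. For large **F** the bound is linear in $d$. This makes the local-global theorems for such forms effective, and answers for them a question of Colliot-Thélène and Swinnerton-Dyer.

## § 1. Introduction

Let $\mathbf F$ be a finite field of characteristic $p$, with $q$ elements. The *height* of a point of projective space over $\mathbf F(t)$ is the largest degree of its coordinates, these being taken to be coprime polynomials.

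Colliot-Thélène and Swinnerton-Dyer [CT/SD12] showed that the Brauer–Manin obstruction governs the existence of rational points on cubic surfaces $f+tg=0$, with $f$ and $g$ constant. They went on to ask how small a solution can be found.

**Question** *Is there a bound $N(d)$ such that every soluble cubic form in five variables over $\mathbf F[t]$, with coefficients of degree at most $d$, has a zero of height at most $N(d)$?*

For given $\mathbf F$ and $d$ there are finitely many forms, so what is at stake is uniformity in $\mathbf F$ and growth in $d$. In ten or more variables, Chevalley's theorem gives a linear bound. Over $\mathbf Z$, polynomial bounds are known for forms in many variables [B/D/E12].

The existence of solutions is now well understood. The Hasse principle for nonsingular forms was proved in at least 8 variables for $p>3$ by Browning and Vishe [B/V15], and in at least 6 variables for $p>5$ by Tian [T17]. For smooth cubic surfaces and $p\ne3$, the Brauer–Manin obstruction is the only one. This follows from Tian's theorem on zero-cycles ([T25], extended in [T/X26]) and the recent proof of the Cassels–Swinnerton-Dyer conjecture for surfaces by Alexeev and Schreieder [A/S26]. Tian's theorem rests on the descent of algebraic equivalence classes of curves [K/T25], and comes with no bound on heights. We prove the following.

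**Main Theorem** *There is an absolute constant $C$ with the following property. Assume $p\ne3$. Let $G$ be a cubic form in $n\ge4$ variables, nonsingular over $\mathbf F(t)$, whose coefficients are polynomials of degree at most $d$, where $d\ge1$. Suppose that $G=0$ has points in all completions of $\mathbf F(t)$ and, if $n=4$, that there is no Brauer–Manin obstruction. Then $G$ has a zero of height at most*
$$C\,d\,(1+d/\log q)^2 .$$

Thus $N(d)=O(d^3)$ for nonsingular forms. When $\log q\ge d$ the bound is linear, which is the best possible order. Indeed
$$x_0^3+tx_1^3+t^2x_2^3=t^{3e}(x_3^3+tx_4^3)$$
is soluble, and in every nonzero polynomial solution $x_0,x_1,x_2$ are divisible by $t^e$ and not all zero. Singular forms and characteristic 3 are not treated here.

The idea is to start from the small points which Tsen's theorem gives over $\overline{\mathbf F}(t)$. In sections 2 and 4 we produce such a point which is joined to its Frobenius conjugate by small families of points, all close to one another at the bad places. In section 3 we turn this into a Frobenius-stable irreducible family of points of height $O(d)$. Section 5 deals with higher dimensions and small fields.

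## § 2. A parametrization of cubic surfaces

We shall use three known results.

**Theorem 1** (Alexeev and Schreieder, [A/S26], Theorem 1.2) *A cubic form in 4 variables over any field which has a nontrivial zero in an extension of degree prime to 3 has one in the ground field.*

**Theorem 2** (Colliot-Thélène, [CT83], Theorem A) *Let $M$ be a perfect field all of whose finite extensions have trivial Brauer group. On a smooth projective geometrically rational surface over $M$, zero-cycles of the same degree are rationally equivalent.*

**Theorem 3** (Kollár, [K04], Theorem 23) *On a smooth projective separably rationally connected variety over a large field $\Lambda$, such as a field of Laurent series, any two R-equivalent points lie in $c(\mathbf P^1(\Lambda))$ for some very free curve $c$ defined over $\Lambda$.*

In this section $K$ is an infinite field, $X\subset\mathbf P^3_K$ is a smooth cubic surface $G=0$, and $V=\mathrm{Sym}^2X$. For each $n$ prime to 3, Theorem 1 over the function field of $\mathrm{Sym}^nX$ gives a $K$-rational map $\rho_n:\mathrm{Sym}^nX\dashrightarrow X$. We fix these maps.

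To bring arbitrary cycles into their domains we use Segre's tangent construction (compare [K02]).

**Lemma 4** *There is a $K$-rational map $\Phi:X\times\mathbf A^m\dashrightarrow V$ which, for every geometric point $y$ of $X$, is defined on a nonempty open subset of $\{y\}\times\mathbf A^m$ and is dominant on it.*

*Proof* Take $y=(0:0:0:1)$ and write $G=w^2G_1+wG_2+G_3$. Projection from $y$ is inseparable only if the characteristic is 2 and $G_2=0$. But then $\partial G/\partial w=0$, and a common zero of the other three derivatives would be a singular point. So a general line through $y$ meets $X$ in two further distinct points $x_1,x_2$, which lie on no line of $X$.

If $x\in X$ lies on no line, the tangent section $C_x$ is an integral cubic whose only singularity is a double point at $x$. Let $l\subset\mathbf P^3$ be a general line. Join $x$ to the point where $l$ meets the tangent plane, and call $x(l)$ the residual intersection with $X$. It is a general point of $C_x$. The curves $C_{x'}$ for general $x'\in C_x$ are distinct, so the points $x(l)(l')$ are dense in $X$.

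Take as parameters a vector, giving the line through $y$, and four $4\times4$ matrices $A_1,\dots,A_4$. Put $l_i=\langle A_1x_i,A_2x_i\rangle$ and $l_i'=\langle A_3x_i,A_4x_i\rangle$. These four lines are arbitrary, since $x_1\neq x_2$. Hence $\Phi=x_1(l_1)(l_1')+x_2(l_2)(l_2')$ has the required property. QED

Let $M$ be an extension of $K$, let $B$ be an étale $M$-algebra of degree $n$ prime to 3, and let $z\in X(B)$ and $u\in B^m$. Writing $(z_i,u_i)$ for the $n$ geometric values of $(z,u)$, put
$$\tau(z,u)=\rho_{2n}\Big(\sum_i\Phi(z_i,u_i)\Big)\in X(M).$$
By Lemma 4, for each $z$ this is defined for $u$ in a nonempty open subset of the affine $M$-space $B^m$. When $(B,z,u)$ varies in a family, with $B$ finite étale over the base, $\tau$ is a morphism on the open set where the formula is defined.

It follows that the R-equivalence class of $\tau(z,u)$ does not depend on $u$. It is also the same for two members of a family $(B,z)$ over an open subset of $\mathbf P^1_M$, as one sees by interpolating $u$.

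In particular this class depends only on the effective cycle $Z$ defined by $z$. Indeed the part of $B$ above a closed point of $X_M$ is an étale algebra over an infinite field, and two such algebras of equal degree are joined by a pencil of monic polynomials. We denote the class by $\tau(Z)$.

**Lemma 5** *Let $M$ be perfect. Let $Z,Z'$ be rationally equivalent effective zero-cycles on $X_M$, of degree prime to 3. There is an effective zero-cycle $W$ defined over $K$, of degree divisible by 3, such that $\tau(Z+W)=\tau(Z'+W)$.*

*Proof* Write $Z-Z'$ as the sum of the images of divisors of nonconstant functions $f_j$ on smooth projective curves mapping to $X_M$. We may assume that all zeros and poles are simple. Indeed, by Bertini's theorem, for any closed point $P$ of such a curve there is a function with divisor $P+E-E'$, where $E,E'$ are reduced, disjoint and avoid any given finite set. Multiplying by such functions or their inverses removes all multiplicities.

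Each $f_j$ is now a finite map to $\mathbf P^1$, étale above $0$ and $\infty$. Let $Z_j,Z_j'$ be the images of these two fibres. Replacing $Z_j$ by $Z_j'$ inside an effective cycle does not change $\tau$. Hence $\tau(Z+W')=\tau(Z'+W')$ for every $W'\ge\sum(Z_j+Z_j')$ of degree divisible by 3.

Every closed point of $X_M$ lies in a finite étale intersection of $X$ with two surfaces of large degree. Take for $W'$ a sum of such intersections. Those of given degrees are parametrized by an open subset of an affine space over $K$. So we may replace each by one defined over $K$ without changing either side. QED

**Lemma 6** *Let $K\subset L\subset M$ be fields, and let $a\in X(L)$ and $b\in X(M)$ be R-equivalent over $M$. There exist an integer $n$ prime to 3, and a quadruple $\varphi$ of polynomials in $N$ variables over $L$ with $G(\varphi)=0$, such that the following holds.*

*For each $u\in(M^n)^m$ for which $b'=\tau((b,\dots,b),u)$ is defined, there is $\lambda\in M[\varepsilon,\varepsilon^{-1}]^N$ such that $\varphi(\lambda)=\varepsilon^\kappa f$, where $\kappa\in\mathbf Z$, $f\in M[\varepsilon]^4$, and $f(0)$ is a nonzero vector representing $b'$.*

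*Proof* Put $\Lambda=M((\varepsilon))$. Theorem 3, followed by a change of parameter, gives a very free curve $c$ over $\Lambda$ with $c(0)=a$ and $c(1)=b$. Let $\delta$ be its degree, and put $n=3\delta-1$.

Fix a vector $\hat a\in L^4$ representing $a$. Let $\mathcal V$ be the affine $L$-space of quadruples $v(s)$ of polynomials of degree at most $\delta$ with $v(0)=\hat a$. We regard $c$ as a point of $\mathcal V(\Lambda)$.

The map $v\mapsto G(v)/s$, from $\mathcal V$ to polynomials of degree at most $n$, is smooth at $c$. Indeed its differential is induced on global sections by the surjection
$$\nabla G(c):\mathcal O(\delta-1)^4\to\mathcal O(3\delta-1).$$
The kernel is an extension of $c^*T_X(-1)$ by $\mathcal O(-1)$, so it has no $H^1$.

Choose distinct $\theta_1,\dots,\theta_n\in\Lambda$ close to 1. By the implicit function theorem, for small $\eta\neq0$ there is $v\in\mathcal V(\Lambda)$ close to $c$ with
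$$G(v)=\eta\,s\prod(s-\theta_i).$$
The points $v(\theta_i)$ then lie on $X$ and reduce to $b$ modulo $\varepsilon$.

For general $v\in\mathcal V$, the class of $v$ modulo $G(v)/s$ is a point of $X$ in an étale algebra of degree $n$. Let $w$ be an $m$-tuple of polynomials of degree less than $n$. Then $(v,w)\mapsto\tau(v,w)$ is an $L$-rational map from an affine space to $X$. Let $\varphi$ represent it by coprime polynomials.

Take the $v$ constructed above, and $w$ with $w(\theta_i)=u_i$. The map is defined at $(v,w)$, and its value reduces to $b'$. Both properties persist when we truncate the coordinates of $(v,w)$ far enough. This gives $\lambda$. QED

Call an extension of fields a *tower* if it is a finite succession of steps of the following two kinds:

(i) a finite purely inseparable extension;

(ii) the function field of the variety of idempotents of reduced rank one in a central simple algebra over a finite separable extension, viewed as a variety over the ground field by restriction of scalars.

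The variety in (ii) is geometrically integral, and the algebra splits after this step. Transfinite iteration, as in Merkurjev's construction, embeds any field in a filtered union of towers which satisfies the hypothesis of Theorem 2.

**Theorem 7** *Let $L$ be a perfect extension of $K$ with $X(L)\ne\emptyset$. There exist:*

*(1) a rational map $\Psi:V\dashrightarrow X$, defined over $K$;*

*(2) a quadruple $\varphi$ of polynomials in $N$ variables over $L$, with $G(\varphi)=0$;*

*(3) an integral affine $L$-variety $T$ and a dominant morphism $\pi:T\to V_L$, with image in the domain of $\Psi$, such that $L(T)/L(V)$ is a tower;*

*(4) a vector $\lambda\in L[T][\varepsilon,\varepsilon^{-1}]^N$ with $\varphi(\lambda)=\varepsilon^\kappa f$, where $f\in L[T][\varepsilon]^4$, and $f|_{\varepsilon=0}$ has an invertible coordinate and represents $\Psi\circ\pi$.*

*Proof* Let $M$ be a union of towers over $L(V)$ as above. The generic point of $V$ is a cycle $Z$ of degree 2 over $K(V)$. Let $y_0\in X(L)$. By Theorem 2, $Z$ is rationally equivalent to $2y_0$ over $M$. Take $W$ as in Lemma 5.

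The class $\tau(Z+W)$ has a representative $b\in X(K(V))$, and $\tau(2y_0+W)$ has a representative $a\in X(L)$. These are R-equivalent over $M$. Apply Lemma 6 with $u$ defined over $K(V)$. Then $b'\in X(K(V))$ defines $\Psi$. The coefficients of $\lambda$ lie in a finite tower, and we take for $T$ a small enough affine model of it. QED

## § 3. Families of sections stable under Frobenius

From now on $p\neq3$, and $k=\overline{\mathbf F}$. We write $\sigma$ for the Frobenius automorphism of $k/\mathbf F$, acting trivially on $t$. In this section all implied constants are absolute.

We first record the cost of the chord construction.

**Lemma 8** *Let $G$ be a cubic form over $\mathbf F[t]$ with coefficients of degree at most $d$, and let $\mathbf F'/\mathbf F$ have degree $r=2^a$. If $G$ has a zero of height at most $h$ over $\mathbf F'(t)$, it has one of height at most $r^2(h+d)$ over $\mathbf F(t)$.*

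*Proof* It suffices to obtain the bound $4h+d$ when $r=2$. If $y$ is the given zero, then $G(\lambda y+\mu\,\sigma y)=\lambda\mu(A\lambda+\sigma(A)\mu)$ with $\deg A\le3h+d$. The vector $\sigma(A)y-A\,\sigma y$ is a zero of $G$, and $\sigma$ changes its sign. If it is nonzero, a constant multiple of it is the required point. Otherwise $G$ vanishes on the span of $y$ and $\sigma y$, and we take a nonzero vector $\alpha y+\sigma(\alpha y)$ with $\alpha\in\mathbf F'$. QED

Let $X$ be a smooth cubic surface $G=0$ over $\mathbf F(t)$, with coefficients of degree at most $d$. Let $S$ be a nonempty finite set of places containing those of bad reduction, and let $U=\mathbf P^1\setminus S$.

Suppose given a point $z_v\in X(\mathbf F(t)_v)$ for each $v\in S$. Let $\delta_v$ be the least valuation of the derivatives of $G$ at $z_v$, with $G$ and $z_v$ taken primitive at $v$. Let $D=\sum_{v\in S}D_v\,v$ with $D_v>\delta_v$.

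Modify the closure of $X$ in $\mathbf P^3\times\mathbf P^1$ above each $v\in S$, by substituting $\xi=z_v+\varpi^{D_v}\xi'$ in affine coordinates, where $\varpi$ is a uniformizer. After division by $\varpi^{D_v+\delta_v}$ the equation reduces to a nonzero linear form. We obtain a smooth quasi-projective model $\mathcal X\to\mathbf P^1_{\mathbf F}$, whose fibres above $S$ are affine planes. Its sections over $k$ are the points of $X(k(t))$ congruent to $(z_v)$ modulo $D$.

A *link* from a section $y$ to a section $y'$ is a rational map $\mathbf P^1\times\mathbf A^1\dashrightarrow\mathcal X_k$ over $\mathbf P^1$, regular along $S\times\mathbf A^1$, which restricts to $y$ at $0$ and to $y'$ at $1$. Its height is that of its general member. We fix an integer $e\ge d+\deg D$.

**Trees.** We use the deformation theory of combs ([K96], Chapter II, and [G/H/S03]). A *tree* is a morphism from a connected nodal projective curve of arithmetic genus zero to $\mathcal X_k$, of degree one over $\mathbf P^1$. It consists of a section, the *handle*, with vertical trees attached above $U$. Its height is its degree with respect to $\mathcal O_{\mathbf P^3}(1)$.

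A section or vertical rational curve is *free* if the pull-back of the relative tangent bundle $\mathcal T$ is globally generated. A free curve can follow any small motion of one of its points. A genus zero union of free curves can be smoothed to a free curve, keeping one point fixed.

A *family* is an irreducible component of the scheme of sections of $\mathcal X_k$ whose general member is free. A tree $g$ is *regular* if its obstruction space vanishes (the source being allowed to vary) and it deforms to a free section. It then determines a unique family $[g]$. Its small deformations are regular, with the same family.

Recall the description of obstructions. Let $g:\Gamma\to Z$ be a map from a nodal curve to a smooth variety, and let $o$ be either empty or a smooth point whose image is to stay fixed. The obstruction space is dual to the kernel of
$$dg^*:H^0(\Gamma,g^*\Omega_Z\otimes\omega_\Gamma(o))\to H^0(\Gamma,\Omega_\Gamma\otimes\omega_\Gamma(o)).\tag{1}$$
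If no $\omega\neq0$ has $dg^*\omega$ supported within a single node, then deformations are unobstructed and the general one smooths all nodes.

Now attach a free curve at a smooth point $x$, with tangent vector $\xi$. The source of (1) does not change, because its elements vanish on the new component. The coefficient of the torsion part of $dg^*\omega$ at the new node is $\langle\omega(x),\xi\rangle$. In particular, attaching a free vertical curve to a regular tree gives a regular tree.

**Large classes.** Let $Y$ be a smooth fibre. Choose a blow-down $Y\to\mathbf P^2$, with exceptional curves $E_1,\dots,E_6$, and let $\ell$ be the pull-back of a line. Call $\beta\in\mathrm{Pic}\,Y$ *large* for this blow-down if
$$\beta\cdot E_i\ge0\ \text{ for all } i,\qquad \beta\cdot\ell>\sum\beta\cdot E_i .$$

**Lemma 9** *Let $\beta$ be large. The morphisms $\mathbf P^1\to Y$ of class $\beta$ which send $\infty$ to a given point $x\notin\bigcup E_i$ are free, and form a nonempty irreducible variety.*

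*Proof* Such a morphism is given by a triple of binary forms of degree $\beta\cdot\ell$. The inverse images $\Delta_i$ of the $E_i$ are disjoint divisors on $\mathbf A^1$. For given $\Delta_i$ and $x$, the conditions on the triple along the $\Delta_i$ and at $\infty$ are linear. They are independent, and remain so when one more point is added to $\sum\Delta_i+\infty$.

Hence a general solution has no base point and exactly the prescribed inverse images. The morphisms thus form an open subset of a projective bundle over the variety of all $(\Delta_1,\dots,\Delta_6,x)$, meeting every fibre. This gives irreducibility. It also shows that evaluation at $\infty$ is smooth, which means that the curves are free. QED

As the fibre varies, the pairs consisting of a blow-down and a large class form a disjoint union of finite étale covers of $U_k$. We call a connected component a *letter*, and a product of letters a *word*. The height of a word is the sum of the degrees of its letters.

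Let $M$ be a family and $b$ a letter. Consider the trees made of a free member of $M$ and a curve of type $b$, attached off the exceptional curves. They are regular, and by Lemma 9 they form an irreducible variety. So they determine a family $M*b$.

More generally, attaching such a curve to any regular tree $g$ gives the family $[g]*b$: deform $g$ to a free section and let the curve follow. Hence these operations commute, and $M*w$ is defined for every word $w$.

We write $M\sim M'$ if $M*w=M'*w'$ for words of height $O(e)$. By a *twisted cubic* we shall mean a curve of class $\ell$ for some blow-down, attached off the exceptional curves.

**Lemma 10** *Any section of height at most $e$ can be made into a regular tree by attaching $O(e)$ twisted cubics. If $g,g'$ are obtained in this way from two sections joined by a link of height at most $e$, then $[g]\sim[g']$.*

*Proof* (a) Suppose two regular trees $g_1,g_2$ are obtained from one tree by attaching twisted cubics, which form words $w_1,w_2$. Move the points of attachment apart and attach both sets. This gives $[g_1]*w_2=[g_2]*w_1$.

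(b) Let $h$ be a stable tree of height at most $e$. We claim that by attaching $O(e)$ twisted cubics we can arrange that:

- the whole tree $h^+$ is regular;
- the handle, together with the twisted cubics attached to it, is a regular tree $h_0^+$;
- each vertical tree of $h$, together with its twisted cubics, can be smoothed in its fibre to a free curve, keeping the point of attachment fixed.

The lines through any point of a smooth fibre lie in a tritangent plane, and some blow-down contracts none of the three lines in this plane. So twisted cubics can be attached at any point above $U$, with general vertical tangent.

In each of the three cases, consider the source of (1). Here $o$ is a point of the handle in the first two cases, and the point of attachment in the third. No nonzero $\omega$ kills all vertical vectors: in the first two cases this is because the pull-back of $T_{\mathbf P^1}$, twisted by $-o$, has no $H^1$. If the source has dimension $\nu$, we can therefore attach $2\nu$ twisted cubics so that every $\omega\neq0$ has $\langle\omega(x),\xi\rangle\ne0$ for at least two of them. The resulting pointed map is unobstructed and smoothable. Its smoothings are unobstructed with $o$ fixed, hence free. Further attachments preserve all this.

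It remains to bound $\nu$. The vector fields $(\partial_iG)\partial_j-(\partial_jG)\partial_i$ are sections of $\mathcal T(1,d)$ which generate it above $U$. They have poles of order at most $D_v$ along the fibre at $v$. Therefore $h^1(\mathcal T(-o))$ is $O(e)$ on the handle, and is at most twice the height on a vertical tree. On the whole tree it is at most the sum of these numbers. This proves the claim, and the first assertion of the lemma.

(c) We have $[h^+]\sim[h_0^+]$. Indeed, $h^+$ deforms to a free member of $[h_0^+]$ with free curves $C_j$ attached, of total height $O(e)$. We may assume that they are attached at points lying on no line.

Choose a blow-down of the fibre containing $C_j$. Attach to $C_j$ a curve of class $n_j\ell$, where $n_j=1+6\deg C_j$. The new tree has family $[h^+]*\prod(n_j\ell)$. The classes $C_j+n_j\ell$ are large. Smoothing each $C_j$ together with the curve attached to it shows that this family is also $[h_0^+]*\prod(C_j+n_j\ell)$.

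(d) After finite base change, a link extends to a flat family of stable trees over an irreducible curve. The general member is a section. Two special members $h,h'$ have the given sections as handles. No vertical component appears above $S$, since the link is regular there.

Construct $h^+$ and $h'^+$ as in (b). The attached curves follow $h$ and $h'$ to nearby members. So a general member becomes a regular tree of family $[h^+]$ by one set of $O(e)$ attachments, and one of family $[h'^+]$ by another. By (a) and (c),
$$[g]\sim[h_0^+]\sim[h^+]\sim[h'^+]\sim[h_0'^+]\sim[g'].$$
QED

Fix a smooth geometric fibre $Y$. Let $\mathcal G_0\subset\mathcal G\subset W(E_6)$ be the geometric and arithmetic monodromy groups. Let $P$ be the group of coinvariants of $\mathrm{Pic}\,Y$ under $\mathcal G_0$. Each word $w$ has a class $[w]\in P$, compatibly with the action of $\sigma$. There are finitely many possibilities for these groups and for this action, so all estimates concerning them are uniform.

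Let $\Theta$ be the product of the letters $7\ell-\sum E_i$ over the 72 blow-downs of $Y$. This word is fixed by $\sigma$.

Fix also one blow-down, and put $\beta=7\ell-\sum E_i$. If $\alpha\in\mathrm{Pic}\,Y$ has size $O(e)$, then $\alpha+j\beta$ is large for all $j$ beyond a bound which is $O(e)$. In particular:

(2) *if $\alpha\in P$ has size $O(e)$, then for some $j=O(e)$ the element $\alpha+j[\Theta]$ is the class of a word of height $O(e)$.*

**Lemma 11** *If $w,w'$ are words of height $O(e)$ with $[w]=[w']$, there is $j=O(e)$ such that $M*w\Theta^j=M*w'\Theta^j$ for every family $M$.*

*Proof* Represent the letters of $w$ and $w'$ by classes on $Y$, with sums $\alpha$ and $\alpha'$. These classes are nef, so their total size is $O(e)$. For $j$ beyond a bound $O(e)$ we have
$$M*w\beta^j=M*(\alpha+j\beta).$$
To see this, attach all the curves in a chain inside $Y$, at general points, and smooth the chain. Since $\beta$ divides $\Theta$, this settles the case $\alpha=\alpha'$.

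In general,
$$\alpha-\alpha'=\sum_{\gamma\in\mathcal G_0}(\gamma-1)(b_\gamma-b'_\gamma),$$
where $b_\gamma,b'_\gamma$ have size $O(e)$ and are large for the fixed blow-down. The expressions $w\prod b_\gamma\prod\gamma(b'_\gamma)$ and $w'\prod\gamma(b_\gamma)\prod b'_\gamma$ have the same sum in $\mathrm{Pic}\,Y$.

A class and its transform by $\gamma$ define the same letter. So in both expressions the added factors act as the single large class $b=\sum(b_\gamma+b_\gamma')$. Thus $M*wb\beta^j=M*w'b\beta^j$. Multiplying by a large class $j'\beta-b$, with $j'=O(e)$, gives the result. QED

The next statement is an effective counterpart, for sections, of the descent theorem of Kollár and Tian [K/T25].

**Theorem 12** *There is an absolute constant $c$ with the following property. Suppose some section $y$ of $\mathcal X_k$ is joined to $\sigma y$ by a chain of three links of height at most $e$. Assume one of the following:*

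*(a) the $z_v$ come from a point of $X(\mathbf F(t))$, of any height;*

*(b) $\mathcal G$ is transitive on the 27 lines.*

*If $q\ge c^e$, then $X$ has an $\mathbf F(t)$-point of height at most $ce$.*

*Proof* Make $y$ into a regular tree as in Lemma 10, and let $M$ be its family. By that lemma, $M*w=\sigma M*w'$ for words of height $O(e)$. Put $\alpha=[w]-[w']\in P$. It has degree zero, since $M$ and $\sigma M$ have the same height. We claim that its image in $P/(\sigma-1)P$ is killed by a power of 2.

In case (b), this quotient is generated by the class of one line. The degree identifies it with $\mathbf Z$, so the image is zero.

In case (a), let $n$ be prime to $p$, and let $\chi:P/(\sigma-1)P\to\mathbf Z/n$ be a homomorphism. By the intersection pairing, $\chi$ is a $\mathcal G$-invariant element of $H^2(Y,\mu_n)$.

The curve $U_k$ is affine and the fibres above it have no $H^1$. So $\chi$ comes from a unique class above $U_k$, and this class is fixed by $\sigma$. The other fibres are affine planes. By the Gysin sequence the class extends to some $\eta\in H^2(\mathcal X_k,\mu_n)$, and $\sigma\eta-\eta$ is a combination of classes of fibres.

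It follows that $\langle\eta,\sigma s\rangle-\langle\eta,s\rangle$ is independent of the section $s$. It is zero, because $\mathcal X$ has a section defined over $\mathbf F$. The degree of $\eta$ on trees is invariant under deformation, so $\chi(\alpha)=0$.

Hence the image of $\alpha$ is torsion of $p$-power order. The torsion of $(\mathrm{Pic}\,Y)_{\mathcal G}$ involves only the primes 2 and 3, since $W(E_6)$ has order $2^7\cdot3^4\cdot5$ and its elements of order 5 permute a basis. As $p\ne3$, the claim follows.

Thus $\alpha$ defines a 2-primary class in $H^1(\mathbf F,P)$. Such a class dies in an extension whose degree $r$ is a bounded power of 2. Replace $\sigma$ by $\sigma^r$, and iterate the relation between $M$ and $\sigma M$. We may then assume $\alpha=\alpha_0-\sigma\alpha_0$, with $\alpha_0$ of size $O(e)$.

By (2), choose a word $w_0$ of class $\alpha_0+j[\Theta]$, and put $M_1=M*w_0$. Then
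$$\sigma M_1*w'w_0=M_1*w\,\sigma(w_0),$$
and the two words have the same class. By (2) again, multiply both by a word which makes this class a multiple of $[\Theta]$. Lemma 11 now gives $\sigma M_1*\Theta^{j'}=M_1*\Theta^{j'}$ with $j'=O(e)$. So the family $M_2=M_1*\Theta^{j'}$ is defined over $\mathbf F_{q^r}$, and has height $e'=O(e)$.

The sections of height $e'$ form an open subset of a closed subset of $\mathbf P^{4e'+3}$, which is defined by linear equations and $O(e)$ cubic equations. By Bézout's theorem, the closure of $M_2$ has degree $\Delta\le3^{O(e)}$.

A geometrically irreducible variety of dimension $N$ and degree $\Delta$ over a finite field has a rational point once the field has more than $\max(2(N+1)\Delta^2,2\Delta^4)$ elements ([C/M06], § 7). We obtain a zero of $G$ of height $O(e)$ over $\mathbf F_{q^r}(t)$. Lemma 8 completes the proof. QED

## § 4. Cubic surfaces over a large field of constants

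**Theorem 13** *There is an absolute constant $C$ with the following property. Let $X$ be a smooth cubic surface over $\mathbf F(t)$ with coefficients of degree at most $d$, where $d\geq 1$ and $q\ge C^d$. Assume either that $X$ has a rational point, or that it has points everywhere locally and its 27 lines are conjugate. Then $X$ has a rational point of height at most $Cd$.*

*Proof* Suppose not. For each $i\ge2$ take a counterexample $(\mathbf F_i,X_i,d_i)$ with $C=i$. Fix a nonprincipal ultrafilter on the indices. Sequences are taken modulo this ultrafilter, and "almost all" refers to it. A sequence of real numbers is *bounded* if it is at most a constant times $d_i$ for almost all $i$. Write $k_i=\overline{\mathbf F}_i$.

Let $K$ be the field of sequences $a_i\in\mathbf F_i(t)$ of bounded degree. The $X_i$ define a smooth cubic surface $X$ over $K$, and by assumption $X(K)=\emptyset$.

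Let $L$ be the perfect closure of the field of sequences $a_i\in k_i(t)$ of bounded degree. Tsen's argument gives solutions whose degree is linear in that of the coefficients. So $L$ is a $C_1$ field. In particular $X(L)\ne\emptyset$, and finite extensions of $L$ have trivial Brauer group.

Let $S_i\subset\mathbf P^1(k_i)$ consist of $\infty$ and the zeros of the resultant of the derivatives of the equation of $X_i$. Its cardinality is bounded. Let $\mathcal R$ be the perfect closure of the ring of sequences in $\prod_{v\in S_i}k_i(t)_v$ for which $\sum_v\max(0,-v(a_v))$ is bounded. If $K$ has characteristic $p>0$, taking these closures amounts to allowing $t^{1/p^j}$ in place of $t$, with $j$ independent of $i$. If $K$ has characteristic zero, it changes nothing.

Give $\mathcal R$ the topology whose basic neighbourhoods of 0 are defined by $v(a_v)\ge D_v$ for all $v$, with $D$ effective of bounded degree. It need not be Hausdorff. It is a ring topology, and $L$ is dense by the Chinese remainder theorem. The units form an open set on which inversion is continuous, and $L^*$ contains arbitrarily small elements. In characteristic $p$, taking $p$-th roots is continuous. The Frobenius automorphisms of the $k_i/\mathbf F_i$ induce an automorphism $\sigma$ of $L/K$ and a homeomorphism of $\mathcal R$.

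If finitely many elements generate the unit ideal of $\mathcal R$, we can partition the $S_i$ so that on each part one of them is a unit. Hence, just as for a local ring, the $\mathcal R$-points of an $L$-variety carry a functorial topology, and open subvarieties give open subsets.

We need two lemmas about $\mathcal R$.

**Lemma 14** *Let $Z$ be an $L$-variety, $z\in Z(\mathcal R)$, and $\Omega\subset Z\times\mathbf A^m$ an open set meeting the fibre above every point in the image of $z$. Then $(z,u)\in\Omega(\mathcal R)$ for some $u\in K^m$.*

*Proof* The complement of $\Omega$ pulls back to a closed subscheme of $\mathbf A^m_{\mathcal R}$. It is defined by finitely many polynomials $g_j$, whose coefficients generate the unit ideal. Let $\mu_v$ be the least valuation at $v$ of these coefficients. Then $\sum\max(0,\mu_v)$ is bounded.

At each $v$, some $g_j$, divided by a coefficient of valuation $\mu_v$, has nonzero reduction. The product of these reductions has bounded degree, which is less than $q_i$ for almost all $i$. So it does not vanish at some $u_i\in\mathbf F_i^m$. Then $\min_jv(g_j(u))=\mu_v$ for all $v$, and the $g_j(u)$ generate the unit ideal. QED

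**Lemma 15** *Let $\pi:T\to Z$ be a dominant morphism of integral $L$-varieties such that $L(T)/L(Z)$ is a tower. There is a nonempty open $Z'\subset Z$ such that every $x\in Z'(\mathcal R)$ has a lift $\xi\in T(\mathcal R)$ with the following property: in any neighbourhood of $\xi$, all points of $Z'(L)$ close enough to $x$ have a lift belonging to $T(L)$.*

*Proof* We may shrink $T$ at will, so by induction it suffices to treat one step. For a purely inseparable step, $\pi$ is a finite universal homeomorphism after shrinking. It is then bijective on $L$-points and a homeomorphism on $\mathcal R$-points.

In the other case we may assume that $Z$ is affine and carries an algebra $\mathcal B$, free as a module and Azumaya over its étale centre. We may also assume that $T$ is open in the scheme of rank one idempotents of $\mathcal B$, and meets every fibre.

We first find a rank one idempotent in $\mathcal B_x$. At each $v$, this algebra is a product of matrix algebras over finite separable extensions of a Laurent series field over $k_i$. Scale the basis so that its integral span is closed under multiplication. This span lies in a maximal order. That order contains a rank one idempotent, and lies in the dual of the span for the reduced trace form.

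The structure constants belong to $\mathcal R$, and the discriminant of the trace form is a unit of $\mathcal R$. So the coordinates of these idempotents have bounded total pole order. They define a rank one idempotent $\xi\in\mathcal B_x$. By Lemma 14, we may conjugate it so that $\xi\in T(\mathcal R)$.

Let $x'\in Z(L)$ be close to $x$. The vector $\xi$ is nearly idempotent in $\mathcal B_{x'}\otimes\mathcal R$. Iterating $\xi\mapsto3\xi^2-2\xi^3$ at each place gives a nearby idempotent $\xi'\in T(\mathcal R)$ above $x'$.

Since $L$ is $C_1$, the algebra $\mathcal B_{x'}$ also has a rank one idempotent $\xi_0$ over $L$. For $a\in\mathcal B_{x'}$, put
$$g=\xi'a\,\xi_0+(1-\xi')\,a\,(1-\xi_0).$$
Then $\xi'g=g\xi_0$. Over an algebraically closed field two rank one idempotents are conjugate, so $g$ is invertible for general $a$. By Lemma 14 we can choose $a$ such that $g$ is invertible over $\mathcal R$. Approximate $g$ by $g'\in\mathcal B_{x'}$. Then $g'\xi_0g'^{-1}$ is the required lift. QED

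We return to Theorem 13. Apply Theorem 7 to $K\subset L$. Let $V'\subset V_L$ be given by Lemma 15, and shrink it so that $\Psi$ is defined on it.

*Step 1. For every $x\in V'(\mathcal R)$, the point $\Psi(x)$ lies in the closure of $X(L)$.*

Lift $x$ to $\xi\in T(\mathcal R)$. For small $\varepsilon\in L^*$, the vector $\varphi(\lambda(\xi,\varepsilon))=\varepsilon^\kappa f(\xi,\varepsilon)$ has a unit coordinate and represents a point close to $\Psi(x)$. Now approximate $\lambda(\xi,\varepsilon)$ by a point of $L^N$.

*Step 2. Choice of the local points.*

Choose local points of $X_i$ at the places of $\mathbf F_i(t)$ below $S_i$. In the first case of the theorem, let them all come from a rational point. They define $y\in X(\mathcal R)$. By Lemmas 4 and 14, there are $u,u'\in K^m$ such that
$$x_0=\Phi(y,u)\in V'(\mathcal R),\qquad x=\Phi(\Psi(x_0),u')\in V'(\mathcal R).$$
By Step 1 and the continuity of $\Phi$, the point $x$ lies in the closure of $V'(L)$. Put $z=\Psi(x)$.

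All the maps used are defined over $K$. So $x$ is fixed by $\sigma$, and for almost all $i$ the point $z$ is given by points $z_v\in X_i(\mathbf F_i(t)_v)$. In the first case these come from a single rational point.

Let $D_v$ be one more than the valuation of the resultant at $v$. Then $D_v>\delta_v$, and $\deg D$ is bounded. Let $\mathcal X_i$ be the model of section 3 attached to $(z_v)$ and $D$.

*Step 3. The links.*

Lift $x$ to $\xi$ as in Lemma 15. The vector $\hat z=f(\xi,0)$ represents $z$. First choose a small $\varepsilon\in L^*$. Then choose $x_1\in V'(L)$ very close to $x$.

The point $x_2=\sigma x_1$ is also very close to $x$. So $x_1,x_2$ have lifts $\xi_1,\xi_2\in T(L)$ as close to $\xi$ as we wish. Put $l_j=\lambda(\xi_j,\varepsilon)$, and consider the three quadruples of polynomials in $s$
$$f(\xi_1,\varepsilon s),\qquad \varepsilon^{-\kappa}\varphi\big((1-s)l_1+sl_2\big),\qquad f(\xi_2,\varepsilon(1-s)).$$
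They have coefficients in $L$ and satisfy $G=0$. They form a chain from $\Psi(x_1)$ to $\Psi(x_2)=\sigma\Psi(x_1)$.

Our choices make each of them coefficientwise as close as we wish to the constant $\hat z$. So we may assume that at each $v$, after the scaling which makes $\hat z$ primitive, each is congruent to $\hat z$ modulo $\varpi^{D_v}$. For almost all $i$, they are therefore links in $\mathcal X_i$, of bounded height. In characteristic $p$ this holds after replacing $t$ by $t^{1/p^j}$ for a fixed $j$. That replacement preserves boundedness, and preserves hypotheses (a) and (b) of Theorem 12.

Since $q_i\ge i^{d_i}$, Theorem 12 applies for almost all $i$ and gives a point of bounded height. So $X$ has a point in a finite purely inseparable extension of $K$. The degree of this extension is prime to 3. By Theorem 1, $X(K)\ne\emptyset$, a contradiction. QED

## § 5. Hypersurfaces, and arbitrary fields of constants

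**Lemma 16** *Let $5\le n\le9$. Let $X\subset\mathbf P^{n-1}$ be a smooth cubic hypersurface over $\mathbf F(t)$, with coefficients of degree at most $d$ and with points everywhere locally. If $q\ge C^d$, with $C$ a large absolute constant, then $X$ has a smooth hyperplane section with coefficients of degree $O(d)$ and with points everywhere locally. If $n=5$, we may also require its 27 lines to be conjugate.*

*Proof* The set $S$ of bad places has total degree $O(d)$. After a change of coordinate, $\infty\notin S$. For $v\in S$ choose a local point $y_v$, and let $\delta_v$ be the valuation of the gradient there. The resultant of the derivatives shows that $\sum\delta_v\deg v=O(d)$.

Choose a primitive linear form $H_v$ vanishing at $y_v$, whose reduction is not proportional to that of the tangent hyperplane. By Hensel's lemma, any form congruent to $H_v$ modulo $\varpi^{2\delta_v+1}$ defines a section with a point at $v$. All these congruences are satisfied by the forms
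$$H=H_0+\Delta h,\qquad h=\alpha+\beta t,\qquad\alpha,\beta\in\mathbf F^n,$$
for suitable $H_0$ and $\Delta\ne0$ of degree $O(d)$.

At a place outside $S$, every hyperplane section of the reduction has isolated singularities, hence is geometrically integral. It has a smooth rational point by the Lang–Weil estimates, and this point lifts. For smoothness of the section it suffices that a certain nonzero polynomial in $(\alpha,\beta)$ should not vanish, and the degree of this polynomial is independent of $d$.

Now let $n=5$. The surface of lines on a smooth cubic threefold is geometrically irreducible [A/K77]. Hence the lines on the sections $H_0+\Delta h=0$ form a generically étale irreducible cover of degree 27 of the space $\mathbf A^6_k$ of pairs $(t,h)$.

Take as primitive element $w$ a general ratio of linear forms in the Plücker coordinates. The cover is birational to a hypersurface $g(t,h,w)=0$. By Bézout's theorem, $\deg g$ is bounded by a polynomial in $d$.

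By Bertini's theorem ([J83], Théorème 6.3), for general $(\alpha,\beta)$ the polynomial $g(t,\alpha+\beta t,w)$ is irreducible over $k$, of degree 27 in $w$. Noether's irreducibility forms for polynomials of degree $\delta$ have degree at most $12\delta^6$ [Ka95]. So all unsuitable $(\alpha,\beta)$ lie on a hypersurface whose degree is bounded by a polynomial in $d$. This degree is less than $q$, so some point of $\mathbf F^{10}$ avoids it. QED

To pass from the Brauer–Manin condition to solubility we use the following result.

**Theorem 17** (Tian, [T25], Theorem 1.4) *Let $X$ be a smooth projective geometrically rational surface over a global function field, and let $l$ be a prime other than the characteristic. If $X$ has an adelic point orthogonal to its Brauer group, it has a zero-cycle of degree prime to $l$.*

*Proof of the Main Theorem* If $n\ge10$, set all but ten variables equal to zero. Since $10(3d+1)>3(10d+1)$, Chevalley's theorem gives a zero of height at most $3d$.

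So let $n\le9$. If $n=4$, Theorem 17 with $l=3$ and Theorem 1 give a rational point, of unknown height. Solubility, global or local, persists under extension of constants.

Let $C_1$ be a large absolute constant. Let $r$ be the least power of 2 with $q^r\ge C_1^d$, so that $r=O(1+d/\log q)$. Over $\mathbf F_{q^r}(t)$ the form has a zero of height $O(d)$. For $n=4$ this is the first case of Theorem 13. For $n\ge5$, apply Lemma 16 at most five times, and then the second case of Theorem 13.

Lemma 8 now gives a zero over $\mathbf F(t)$ of height $O(r^2d)$. QED

**Remark** Theorem 17 is used only to interpret the Brauer–Manin hypothesis. The bound for soluble forms, and the whole statement for $n\ge5$, do not depend on it. The final step, a point over a tower of quadratic extensions of constants followed by chords, is the one used qualitatively in [CT/SD12] and [T17].

**Remark** The proof gives no numerical value for $C$. The exponent 3 comes entirely from Lemma 8, and we do not know whether $N(d)$ is linear in $d$ over a fixed small field.
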